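# Momentum Computes the Held–Karp Bound in $\tilde O(m/\varepsilon)$ Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a momentum method that approximates the Held–Karp bound of a graph with $m$ edges within a factor $1+\varepsilon$, using $\tilde O(m/\varepsilon)$ work and $\tilde O(1/\varepsilon)$ parallel depth. Earlier nearly linear algorithms need $\tilde O(m/\varepsilon^2)$ time sequentially, or $\tilde O(m/\varepsilon^4)$ work and $\tilde O(1/\varepsilon^4)$ depth in parallel. We obtain the same bounds for the linear relaxation of the $k$-edge-connected spanning subgraph problem, for every $k$ and with an exactly feasible output. The analysis is an estimate sequence in a position-dependent metric, combined with a search that certifies a descent inequality and a first-order inequality.

## 1 Introduction

The Held–Karp bound (Held and Karp, 1970) is the standard lower bound for the metric traveling salesman problem. For a graph $G=(V,E)$ with positive edge costs $c$, consider
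$$
\mathrm{OPT}=\min\Big\{\langle c,x\rangle:\ \sum_{e\in C}x_e\ge k\ \text{ for every cut } C,\quad 0\le x\le 1\Big\}. \tag{$P_k$}
$$
For $k=1$ the upper bounds are redundant, and $2\,\mathrm{OPT}$ is the Held–Karp bound of the shortest-path metric of $G$ (Goemans and Bertsimas, 1993). For general $k$, $(P_k)$ is the usual relaxation of the $k$-edge-connected spanning subgraph problem ($k$-ECSS). Its value is within a factor two of the integral optimum (Jain, 2001).

Although $(P_k)$ has exponentially many constraints, multiplicative weights solve it in $\tilde O(m/\varepsilon^2)$ time (Chekuri and Quanrud, 2017; Chalermsook et al., 2022). Covering programs given as explicit matrices have had accelerated solvers, with dependence $1/\varepsilon$, for a decade. Those solvers read the whole matrix, and even a cycle has $\Theta(n^2)$ minimum cuts. To our knowledge it has remained open whether $(P_k)$ can be solved in time nearly linear in both $m$ and $1/\varepsilon$. We show that it can. Our contributions are the following.

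1. We approximate the Held–Karp bound with $\tilde O(m/\varepsilon)$ work and $\tilde O(1/\varepsilon)$ depth (Theorem 5). The algorithm stores nothing for individual cuts.
2. We obtain the same bounds for $(P_k)$ with arbitrary $k$ (Theorem 6). This uses a penalty that smooths each cut at $O(\log k)$ temperatures at once.
3. We show that the gradient of an exponential sum over all cuts crossing a spanning tree at most twice can be computed exactly with $\tilde O(m)$ work (Lemma 4). This takes the place of the minimum-cut oracle.

## 2 Related Work

**Momentum with a search.** Nesterov et al. (2018) choose the coupling point of an accelerated method by a line search. Alimisis et al. (2021) carry this to Riemannian manifolds. Their estimate sequence is centered at the momentum iterate, and it uses just two facts about the search: the objective did not increase, and a first-order inequality holds. Our analysis is written in a similar form. Our search is different, since it moves along all coordinates at once and gives the first-order inequality on a whole cone. The mirror step is that of Auslender and Teboulle (2006).

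**Explicit covering programs.** Allen-Zhu and Orecchia (2019) and Wang et al. (2016) solve packing and covering programs in time nearly linear in the number of nonzeros and in $1/\varepsilon$. Diakonikolas and Kornowski (2026) recently reached the dependence $1/\varepsilon$ in parallel, improving on Mahoney et al. (2016). We claim nothing new for explicit programs. Raising all profitable variables together, as our search does, goes back to Luby and Nisan (1993) and Young (2001).

**Cut relaxations.** The best previous bounds that we know of are as follows.

| | Program | Work | Depth |
|---|---|---|---|
| Chekuri and Quanrud (2017) | $k=1$ | $\tilde O(m/\varepsilon^2)$ | sequential |
| Chalermsook et al. (2022) | all $k$ | $\tilde O(m/\varepsilon^2)$ | sequential |
| Koh et al. (2025) | all $k$ | $\tilde O(m/\varepsilon^4)$ | $\tilde O(1/\varepsilon^4)$ |
| This paper | all $k$ | $\tilde O(m/\varepsilon)$ | $\tilde O(1/\varepsilon)$ |

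From Chekuri and Quanrud we take the idea of reusing Karger's trees while the edge weights grow. Truncating the weights to handle $x\le1$ follows Chalermsook et al., who build on the knapsack-cover inequalities of Carr et al. (2000). Describing cuts by intervals in a heavy-path order follows Bhardwaj et al. (2020).

## 3 Background

### 3.1 Preliminaries on Cuts and Trees

The graph has $n$ vertices and $m\ge2$ edges, and parallel edges are allowed. A *cut* is the set of edges leaving a nonempty proper subset of $V$. We write $x(C)=\sum_{e\in C}x_e$, and we fix an optimal solution $x^*$ of $(P_k)$. Inequalities and minima of vectors are coordinatewise. The notation $\tilde O$ hides powers of $\log(m/\varepsilon)$. A cut *2-respects* a spanning tree if it contains at most two of the tree's edges.

We use the following known result. Its second part is the form of Karger's tree packing used by Chekuri and Quanrud (2017) and Koh et al. (2025).

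**Proposition 1** (Karger, 2000; in parallel, Geissmann and Gianinazzi, 2018). *Given nonnegative edge weights with minimum cut value $\lambda>0$, each of the following tasks can be done with success probability at least $1/2$, using $\tilde O(m)$ work and polylogarithmic depth:*

1. *find a minimum cut;*
2. *find $O(\log n)$ spanning trees such that every cut of weight at most $1.1\lambda$ 2-respects one of them.*

We repeat each call $O(\log(m/\varepsilon))$ times, keeping the smallest cut or the union of the trees. The constant is chosen so that all calls in this paper succeed simultaneously with probability at least $1-1/m$. From now on we condition on this event.

### 3.2 The Entropic Geometry

We equip the positive orthant with the metric $\|u\|_v^2=\sum_e c_eu_e^2/v_e$ at the point $v$. It is the Hessian metric of the weighted entropy, whose divergence is
$$
D(x,v)=\sum_e c_e\big(x_e\ln(x_e/v_e)-x_e+v_e\big).
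$$
Taylor's formula gives
$$
D(v+\Delta,v)\ge\tfrac13\|\Delta\|_v^2\qquad\text{if }|\Delta|\le v/2. \tag{1}
$$
The minimizer of $\eta\langle g,\cdot\rangle+D(\cdot,v)$ over $[0,1]^E$ is $v^+_e=\min\{1,v_e\exp(-\eta g_e/c_e)\}$. Its optimality condition gives, for all $x\in[0,1]^E$,
$$
\eta\langle g,v^+\rangle+D(v^+,v)+D(x,v^+)\le\eta\langle g,x\rangle+D(x,v). \tag{2}
$$

### 3.3 Basic Assumptions

**Assumption 1.**

1. Arithmetic operations on real numbers, $\exp$ and $\ln$ have unit cost.
2. The graph is $k$-edge-connected, so $k\le m$, and $0<\varepsilon\le1/2$.
3. We have $c_e\ge\varepsilon/m$ for all $e$ and $\mathrm{OPT}\ge1$, and a feasible point of cost at most $2m$ is known.

The third item loses only a factor $1+\varepsilon$. By binary search with Proposition 1, find the least $b$ such that the edges of cost at most $b$ form a $k$-edge-connected spanning subgraph. Some cut has at most $k-1$ edges of cost below $b$, so $\mathrm{OPT}\ge b$. Scale the costs so that $b=1$, and then add $\varepsilon/m$ to each of them. The cost of any $x\in[0,1]^E$ grows by at most $\varepsilon$, and the indicator of the subgraph costs at most $2m$.

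## 4 The Cut Momentum Algorithm

The algorithm runs in phases. A phase receives a feasible point $x^0$ of cost at most $2m$ and an accuracy $\alpha\in[\varepsilon/50,1/25]$. It applies Proposition 1 to the weights $x^0$. Let $\mathcal C$ be the list that contains, for each tree returned, two copies of every cut that 2-respects it. This list is never written down. Set
$$
S=\lceil\log_2k\rceil,\qquad \sigma=\frac{\alpha}{4(S+3)},\qquad a=1+(S+1)\sigma,\qquad N=(S+1)|\mathcal C|,
$$
$$
R=C_0\ln(m/\varepsilon),\qquad T=\lceil R/\sigma\rceil,\qquad U=24mT,\qquad \eta=1/400.
$$
The quantities $N$, $1/\sigma$ and $U/R$ are bounded by fixed polynomials in $m/\varepsilon$. We can therefore choose the absolute constant $C_0$ so that
$$
R\ge400\ln(2m^2)+402,\qquad R\ge\ln(NU),\qquad e^{-R}\le\frac{\sigma\varepsilon}{11m}. \tag{3}
$$

We maintain a vector $X\ge0$ and a *level* $t$, which increases from $10T$ to $11T$. The aim is to keep $X/t$ almost feasible. Violations are measured by a penalty $\Phi(t,X)$. We write
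$$
p(t,X)=-\nabla_X\Phi(t,X),\qquad F(t,X)=\langle c,X\rangle+\Phi(t,X),
$$
and we call $p_e$ the *load* of the edge $e$.

**Definition 1.** A differentiable, jointly convex function $\Phi\ge0$ is *admissible* if the following hold for $t\in[10T,11T]$ and $X,Z\ge0$.

- **(A1)** $p(t,X)\ge0$, and $p(t,Z)\le p(t,X)$ whenever $Z\ge X$.
- **(A2)** $\partial_t\Phi(t,X)\le\langle p(t,X),x^*\rangle$.
- **(A3)** If $\Phi(t,Z)\le U$ and $p(t,Z)\le2c$, then $p(t+1,Z)\le50c$.
- **(A4)** If $v\in(0,1]^E$ and $|\Delta|\le v/2$, then
$$
\Phi(t,Z+v+\Delta)\le\Phi(t,Z+v)-\langle p(t,Z+v),\Delta\rangle+2\sum_ep_e(t,Z)\frac{\Delta_e^2}{v_e}.
$$
- **(A5)** $\Phi(10T,10Tx^0)\le1$. Moreover, $\Phi(11T,X)\le U$ implies $\sum_{e\in C}\min\{1,aX_e/(11T)\}\ge k-2\sigma$ for all $C\in\mathcal C$.

> **Algorithm 1: one phase of Cut Momentum**
>
> 1. Set $X_0=10Tx^0$ and $v_{0,e}=\min\{1,1/(mc_e)\}$. Write $t_i=10T+i$.
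> 2. For $i=0,\dots,T-1$:
>    - $Z_i=\mathrm{Search}(t_i,X_i)$
>    - $Y_i=Z_i+v_i$
>    - $g_i=c-p(t_{i+1},Y_i)$
>    - $v_{i+1,e}=\min\{1,\ v_{i,e}\exp(-\eta g_{i,e}/c_e)\}$
>    - $X_{i+1}=Z_i+v_{i+1}$
> 3. Return $x'=\min\Big\{1,\ \dfrac{aX_T}{(1-2\sigma)\,11T}\Big\}$.

The vector $v_i$ carries the momentum, and the gradient is taken at the look-ahead point $Y_i$. Since $X_i$ only grows, the output satisfies $x'\ge\frac{10}{11}x^0$. A cut that is far from minimum at the start of a phase thus cannot become violated during it. This is why one family of trees serves for the whole phase.

**Coordinate search.** By (A4), the loads determine the smoothness of $\Phi$ in the metric at $v$. The search brings them down to the scale of the costs.

> **Search$(t,X)$.** Let $\rho=1/(2mT)$ and $r_e=\rho/c_e$. While $H=\{e:p_e(t,X+r)>2c_e\}$ is nonempty, double $r_e$ for all $e\in H$. Return $X+r$.

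**Lemma 2.** *Let $\Phi$ be admissible and $\Phi(t,X)\le U$. The search evaluates the loads $O(R)$ times and returns $Z\ge X$ with*
$$
F(t,Z)\le F(t,X)+\frac1T\qquad\text{and}\qquad p(t,Z)\le2c. \tag{4}
$$

The proof is in Appendix A. The second condition says that $\langle\nabla_XF(t,Z),u\rangle\ge-\langle c,u\rangle$ for every $u\ge0$. The two conditions in (4) resemble those of the geodesic search in Alimisis et al. (2021).

**Outer loop.** Start from the point $x$ of Assumption 1 and set $\gamma=2m$. While $\gamma>\varepsilon$, run a phase from $x$ with $\alpha=\gamma/(25(1+\gamma))$, keep the cheaper of $x$ and $x'$, and multiply $\gamma$ by $0.95$.

## 5 Convergence Analysis

We first state the progress made in one phase.

**Lemma 3.** *If $\Phi$ is admissible, Algorithm 1 evaluates the loads $O(RT)$ times and returns a feasible point of $(P_k)$ with*
$$
\langle c,x'\rangle\le\tfrac{10}{11}\langle c,x^0\rangle+\tfrac1{11}\mathrm{OPT}+\alpha\langle c,x^0\rangle .
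$$

Appendix B proves this with an estimate sequence. The next lemma, proved in Appendix C, makes each evaluation cheap.

**Lemma 4.** *Let $W(\xi)=\sum_{C\in\mathcal C}\exp(-\xi(C))$. For any $\xi\in\mathbb R^E$, the gradient $\nabla W(\xi)$ can be computed exactly with $\tilde O(m)$ work and polylogarithmic depth.*

**The Held–Karp bound.** For $k=1$ we use the penalty
$$
\Phi(t,X)=\frac1N\sum_{C\in\mathcal C}\exp\big(t-X(C)\big). \tag{5}
$$

> **Theorem 5.** *With probability at least $1-1/m$, Cut Momentum finds a feasible point of $(P_1)$ of cost at most $(1+\varepsilon)\mathrm{OPT}$, using $\tilde O(m/\varepsilon)$ work and $\tilde O(1/\varepsilon)$ depth. In particular, it approximates the Held–Karp bound within a factor $1+\varepsilon$.*

The proof is in Appendix D.

**The $k$-ECSS relaxation.** For large $k$, no single temperature suits all cuts. A cut with $k-1$ saturated edges has residual demand one, and must be resolved to additive accuracy $\varepsilon$. A cut with no saturated edge gains demand $k$ at each level, and needs temperature about $k$ to keep the loads stable. We use all dyadic temperatures together and give the colder ones slightly more slack.

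Let $q=10T-1$, and let $\phi(u)=u(1+u^q)^{-1/q}$ be a smooth version of $\min\{u,1\}$. Define
$$
h_C(b;t,X)=t\Big(k-\sigma-\sum_{e\in C}\phi(bX_e/t)\Big),\qquad a_s=1+(s+1)\sigma,\qquad\theta_s=k2^{-s},
$$
$$
\Phi(t,X)=\frac1N\sum_{s=0}^S\sum_{C\in\mathcal C}\exp\big(h_C(a_s;t,X)/\theta_s\big). \tag{6}
$$

> **Theorem 6.** *For every $k$, with probability at least $1-1/m$, Cut Momentum with the penalty (6) finds a feasible point of $(P_k)$ of cost at most $(1+\varepsilon)\mathrm{OPT}$, using $\tilde O(m/\varepsilon)$ work and $\tilde O(1/\varepsilon)$ depth.*

The proof is in Appendix E. Its main step shows that each temperature is stabilized by the next hotter one. Together with Jain (2001), the theorem estimates the cost of an optimal $k$-edge-connected spanning subgraph within a factor $2+\varepsilon$ in the same time.

## 6 Discussion

We have reduced the accuracy dependence of nearly linear algorithms for $(P_k)$ from $\varepsilon^{-2}$ to $\varepsilon^{-1}$ sequentially, and from $\varepsilon^{-4}$ to $\varepsilon^{-1}$ in parallel.

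**Comparison with multiplicative weights.** Methods that only ask for a most violated constraint face an $\varepsilon^{-2}$ lower bound on general covering programs (Klein and Young, 2015). Our method lies outside that model, because each gradient aggregates all near-minimum cuts. Lemma 4 shows that this costs no more than one minimum cut, up to logarithmic factors.

**Limitations.** Our logarithmic factors are larger than those of Chekuri and Quanrud (2017), so the sequential gain appears once $1/\varepsilon$ exceeds a power of $\log m$. We count real arithmetic operations and do not analyze rounding. We report no experiments.

**Further improvements.** Randomness enters only through Proposition 1, so a deterministic version of that result would make both theorems deterministic. We do not know whether nearly linear time is possible with a dependence on $\varepsilon$ better than $1/\varepsilon$.

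# Appendix: Proofs

## A Coordinate Search (Lemma 2)

We omit the fixed level $t$. Let $r^j$ be the vector $r$ after $j$ doubling rounds, and let $H_j=\{e:p_e(X+r^j)>2c_e\}$. By (A1), $H_0\supseteq H_1\supseteq\cdots$. An edge of $H_j$ has therefore been doubled in every round, so $c_er^j_e=2^j\rho$.

For $j\ge1$, convexity and $p\ge0$ give
$$
\Phi(X+r^{j-1})-\Phi(X+r^j)\ge\langle p(X+r^j),r^j-r^{j-1}\rangle\ge\sum_{e\in H_j}2c_er_e^{j-1}=2^j\rho|H_j|. \tag{7}
$$
The left side is at most $\Phi(X)\le U$. Hence $H_j$ is empty once $2^j\rho>U$, and the search stops after $J=O(\log(U/\rho))=O(R)$ rounds. At that point $p(Z)\le2c$.

Summing (7) and using $\Phi(X+r^0)\le\Phi(X)$, we get
$$
\langle c,r^J\rangle=m\rho+\sum_{j=0}^{J-1}2^j\rho|H_j|\le2m\rho+\Phi(X)-\Phi(Z).
$$
Since $2m\rho=1/T$, this is the first inequality in (4). ∎

## B Proof of Lemma 3

Define the affine functions
$$
\ell_i(x)=\partial_t\Phi(t_{i+1},Y_i)+\langle g_i,x\rangle .
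$$
By (A2), $\ell_i(x^*)\le\mathrm{OPT}$. The estimate sequence is $\psi_i(x)=\psi_i^*+D(x,v_i)/\eta$, where
$$
\psi_0^*=F(t_0,X_0),\qquad\psi_{i+1}^*=\psi_i^*+\ell_i(v_{i+1})+D(v_{i+1},v_i)/\eta .
$$
We establish two inequalities.

- **C1.** $F(t_i,X_i)\le\psi_i^*+i/T$.
- **C2.** $\psi_{i+1}(x)\le\psi_i(x)+\ell_i(x)$ for all $x\in[0,1]^E$.

**Proof of C2.** This is (2) divided by $\eta$.

We record a consequence. We have $\langle c,v_0\rangle\le1$, and $x_e^*/v_{0,e}\le\max\{1,mc_ex^*_e\}\le2m^2$. Thus $D(x^*,v_0)\le\mathrm{OPT}\ln(2m^2)+1$. By (A5), $\psi_0^*\le10T\langle c,x^0\rangle+1$. Using C2, (3) and $\mathrm{OPT}\ge1$, we obtain for $i\le T$
$$
\psi_i^*+1\le\psi_0(x^*)+T\,\mathrm{OPT}+1\le10T\langle c,x^0\rangle+(T+R)\mathrm{OPT}\le U. \tag{8}
$$

**Proof of C1.** The case $i=0$ holds by definition. Suppose that C1 holds for some $i<T$. By (8), $\Phi(t_i,X_i)\le U$, so Lemma 2 applies and gives
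$$
F(t_i,Z_i)\le\psi_i^*+(i+1)/T\le U,\qquad p(t_i,Z_i)\le2c .
$$
By (A1) and (A3),
$$
0\le p(t_{i+1},Y_i)\le p(t_{i+1},Z_i)\le50c .
$$
It follows that $\eta|g_{i,e}|/c_e\le1/8$, so $\Delta=v_{i+1}-v_i$ satisfies $|\Delta|\le v_i/2$. Since $X_{i+1}=Y_i+\Delta$, (A4) and (1) yield
$$
F(t_{i+1},X_{i+1})\le F(t_{i+1},Y_i)+\langle g_i,\Delta\rangle+100\|\Delta\|_{v_i}^2\le F(t_{i+1},Y_i)+\langle g_i,\Delta\rangle+D(v_{i+1},v_i)/\eta .
$$
Joint convexity of $F$, applied at $(t_{i+1},Y_i)$, gives
$$
F(t_{i+1},Y_i)\le F(t_i,Z_i)+\ell_i(v_i).
$$
Because $\ell_i(v_i)+\langle g_i,\Delta\rangle=\ell_i(v_{i+1})$, these bounds add up to C1 for $i+1$. Each iteration evaluates the loads $O(R)$ times.

**Combining C1 and C2.** By C1 and (8),
$$
F(11T,X_T)\le10T\langle c,x^0\rangle+(T+R)\mathrm{OPT}\le U. \tag{9}
$$
Let $u=aX_T/(11T)$, so that $x'=\min\{1,u/(1-2\sigma)\}$. We check feasibility in two cases.

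*Cuts outside $\mathcal C$.* The minimum cut of $x^0$ is at least $k$, so $x^0(C)\ge1.1k$ by Proposition 1. Since $X_T\ge10Tx^0$ and $x^0\le1$, we have $x'\ge\frac{10}{11}x^0$. Hence $x'(C)\ge k$.

*Cuts in $\mathcal C$.* Let $J=\{e\in C:x'_e=1\}$. If $|J|\ge k$, the cut is covered. Otherwise $k-|J|\ge1$, and (A5) with (9) gives
$$
u(C\setminus J)\ge k-|J|-2\sigma\ge(1-2\sigma)(k-|J|).
$$
Hence $x'(C)\ge k$ again.

For the cost, put $B=\frac{10}{11}\langle c,x^0\rangle+\frac1{11}\mathrm{OPT}$, and note that $\mathrm{OPT}\le B\le\langle c,x^0\rangle$. We have $a/(1-2\sigma)\le1+2(S+3)\sigma=1+\alpha/2$, and $R/T\le\sigma\le\alpha/12$. So (9) implies
$$
\langle c,x'\rangle\le\Big(1+\frac\alpha2\Big)\Big(B+\frac{\sigma}{11}\mathrm{OPT}\Big)\le B+\alpha\langle c,x^0\rangle .\qquad∎
$$

## C Proof of Lemma 4

There are polylogarithmically many trees, so it suffices to treat one. We build a short program for its part of $W$ and then differentiate the program.

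**Cuts as rectangles.** Number the tree edges $1,\dots,n-1$ in heavy-path order (Sleator and Tarjan, 1983). Every tree path is then a union of $O(\log n)$ intervals. Add an index $0$ that lies on no path. For $e\in E$, let $P_e$ be the tree path between its endpoints. For distinct $i,j\in\{0,\dots,n-1\}$, set
$$
C_{ij}=\{e:\text{exactly one of } i,j\text{ lies in }P_e\}.
$$
An edge belongs to a cut exactly when its tree path meets that cut an odd number of times. Thus $C_{ij}$ is the unique cut whose tree edges are $\{i,j\}\setminus\{0\}$. The ordered pairs $(i,j)$ list every 2-respecting cut twice, as required.

The pairs with $e\in C_{ij}$ form the set $(P_e\times P_e^c)\cup(P_e^c\times P_e)$. This is a disjoint union of $O(\log^2n)$ rectangles $I\times J$, and we give each of them the weight $\xi_e$. In total there are $M=O(m\log^2n)$ rectangles, and $\xi(C_{ij})$ is the total weight of those containing $(i,j)$.

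**Summing over all pairs.** Take a balanced binary tree of intervals $K\subseteq\{0,\dots,n-1\}$. Assign each rectangle $I\times J$ to the $O(\log n)$ maximal nodes contained in $J$. Let $b_K(i)$ be the total weight of the rectangles assigned to $K$ with $i\in I$. Then $\xi(C_{ij})=\sum_{K\ni j}b_K(i)$.

For a leaf $\{j\}$, and for a node $K$ with children $K',K''$, define
$$
w_{\{j\}}(i)=\mathbf 1[i\ne j]\,e^{-b_{\{j\}}(i)},\qquad w_K(i)=e^{-b_K(i)}\big(w_{K'}(i)+w_{K''}(i)\big).
$$
Unrolling the recursion gives $\sum_iw_{\mathrm{root}}(i)=\sum_{i\ne j}\exp(-\xi(C_{ij}))$.

Each $w_K$ is piecewise constant in $i$. It can change only next to an index $j\in K$, or at an endpoint of $I$ for a rectangle assigned to $K$ or to a descendant of $K$. The nodes that receive a given rectangle, together with their ancestors, number $O(\log n)$. All the functions $w_K$ therefore have $O((M+n)\log n)$ pieces in total.

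The values of $b_K$ on these pieces are prefix sums of signed rectangle weights. Each value of $w_K$ then takes $O(1)$ further operations. We obtain a straight-line program in $+,-,\times,\exp$ of size $O(m\log^3n)$ and depth $O(\log m)$. Its wiring does not depend on $\xi$. It is found by standard tree computations, sorting and binary search, with $\tilde O(m)$ work and polylogarithmic depth.

**The gradient.** Apply the chain rule backwards through the program (Baur and Strassen, 1983). The derivative with respect to a gate is a sum with one term for each use of that gate. Evaluating these sums by balanced trees multiplies the work by a constant and the depth by $O(\log m)$. ∎

## D Proof of Theorem 5

**Admissibility of (5).** Write $y_C(t,X)=e^{t-X(C)}/N$, so that $p_e=\sum_{C\ni e}y_C$. Convexity and (A1) are immediate.

Since $x^*(C)\ge1$, we have $\partial_t\Phi=\sum_Cy_C\le\sum_Cy_Cx^*(C)=\langle p,x^*\rangle$, which is (A2). Raising the level by one multiplies the loads by $\exp(1)$, which gives (A3).

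For (A4), take a point $\xi$ on the segment from $Z+v$ to $Z+v+\Delta$, so that $\xi\ge Z+v/2$. By Cauchy–Schwarz, the second derivative of $\Phi$ at $\xi$ in the direction $\Delta$ is
$$
\sum_Cy_C(t,\xi)\Delta(C)^2\le\sum_Cy_C(t,Z)\,e^{-v(C)/2}\,v(C)\sum_{e\in C}\frac{\Delta_e^2}{v_e}\le\sum_ep_e(t,Z)\frac{\Delta_e^2}{v_e}.
$$
The last step uses $ue^{-u/2}\le1$ for $u\ge0$. Taylor's formula now gives (A4).

Feasibility of $x^0$ gives $\Phi(10T,10Tx^0)\le1$. If $\Phi(11T,X)\le U$, then (3) gives $X(C)\ge11T-R\ge(1-\sigma)11T$ for $C\in\mathcal C$. Since $\sum_e\min\{1,u_e\}\ge\min\{1,\sum_eu_e\}$ for $u\ge0$, (A5) follows.

**The outer loop.** We claim that $\langle c,x\rangle\le(1+\gamma)\mathrm{OPT}$ throughout. This holds initially by Assumption 1. If it holds before a phase, Lemma 3 gives
$$
\langle c,x'\rangle\le\Big(1+\frac{10}{11}\gamma+\frac1{25}\gamma\Big)\mathrm{OPT}\le(1+0.95\gamma)\mathrm{OPT}.
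$$
So the final point has cost at most $(1+\varepsilon)\mathrm{OPT}$.

There are $O(\log(m/\varepsilon))$ phases. As $\gamma$ decreases geometrically, the values $1/\alpha=25(1+1/\gamma)$ sum to $O(\log m+1/\varepsilon)$. A phase evaluates the loads $O(RT)=\tilde O(1/\alpha)$ times, for a total of $\tilde O(1/\varepsilon)$ evaluations.

Finally, $p(t,X)=-e^t\nabla W(X)/N$. By Lemma 4, each evaluation takes $\tilde O(m)$ work and polylogarithmic depth. Running the algorithm with $\varepsilon/3$ absorbs the normalization of Section 3.3. ∎

## E Proof of Theorem 6

We show that (6) is admissible. Direct differentiation gives $\phi'(u)=(1+u^q)^{-1-1/q}$ and $-\phi''(u)=(q+1)\phi'(u)\,u^{q-1}/(1+u^q)$. Hence $\phi$ is increasing and concave, and for $u\ge0$ and $\mu\ge1$,
$$
\phi(u)\le\min\{u,1\},\qquad|\phi''(u)|\le(q+1)\phi'(u),\qquad\phi'(u/\mu)\le\mu^{q+1}\phi'(u). \tag{10}
$$
The function $h_C(b;t,X)$ is convex in $b$. It is also convex and positively homogeneous in $(t,X)$, being the perspective of a convex function. In particular, $\Phi$ is convex. We will use
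$$
a_s\le2,\qquad\tfrac12<\theta_S\le1,\qquad q+1\le t,\qquad\sigma t\ge10R .
$$
Write
$$
z_{s,C}=\frac{h_C(a_s;t,X)}{\theta_s},\qquad w_{s,e}=\frac{a_s}{\theta_s}\phi'(a_sX_e/t)\le4,\qquad\text{so that}\qquad p_e=\frac1N\sum_s\sum_{C\ni e}w_{s,e}\exp(z_{s,C}).
$$

**Proof of (A1).** Both $w_{s,e}$ and $\exp(z_{s,C})$ are nonnegative and nonincreasing in $X$.

**Proof of (A2) and (A5).** For $x_e\in[0,1]$,
$$
\phi(a_sx_e)=x_e(x_e^q+a_s^{-q})^{-1/q}\ge x_e(1-a_s^{-q}).
$$
By (3), $a_s^{-q}\le e^{-q\sigma/2}\le e^{-R}\le\sigma/k$. Therefore
$$
h_C(a_s;1,x)\le0\qquad\text{for every feasible }x. \tag{11}
$$
A convex homogeneous function is subadditive. So (11) shows that $h_C(a_s;\cdot)$ is nonincreasing in the direction $(1,x^*)$, and the same then holds for $\Phi$. This is (A2).

Applying (11) to $x^0$ gives $\Phi(10T,10Tx^0)\le1$. If $\Phi(11T,X)\le U$, then $h_C(a_S;11T,X)\le\theta_SR\le R$ by (3). Since $a_S=a$, (10) yields
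$$
\sum_{e\in C}\min\Big\{1,\frac{aX_e}{11T}\Big\}\ge k-\sigma-\frac R{11T}\ge k-2\sigma .
$$

**Proof of (A3).** Suppose $\Phi(t,Z)\le U$. By (3), every exponent at $(t,Z)$ is at most $R$. Fix $s$ and $C$, and let $z$ and $z^+$ be the values of $z_{s,C}$ at $(t,Z)$ and $(t+1,Z)$. We claim that
$$
z^+\le\max\{z+2,\ 1-2R\}. \tag{12}
$$
For $s=0$, the quantity $t\phi(a_0Z_e/t)$ is nondecreasing in $t$, because $\phi$ is concave and $\phi(0)=0$. Since $\theta_0=k$, we get $z^+\le z+1$.

For $s\ge1$, the definition of $h_C$ gives
$$
h_C(a_s;t+1,Z)=\Big(1+\frac1t\Big)\,h_C\Big(\frac{a_st}{t+1};\,t,Z\Big).
$$
Moreover,
$$
\frac{a_st}{t+1}=(1-\lambda)a_s+\lambda a_{s-1},\qquad\text{where}\qquad\lambda=\frac{a_s}{\sigma(t+1)}\le\frac1{5R}.
$$
The hotter temperature supplies the bound $h_C(a_{s-1};t,Z)\le\theta_{s-1}R=2\theta_sR$. By convexity in $b$,
$$
z^+\le\Big(1+\frac1t\Big)\big((1-\lambda)z+2\lambda R\big).
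$$
If $z\ge-2R$, the last bracket is at most $z+1$, so $z^+\le z+1+(R+1)/t\le z+2$. If $z<-2R$, the bracket is at most $1-2R<0$, so $z^+\le1-2R$. This proves (12).

By (10), raising the level multiplies $w_{s,e}$ by at most $(1+1/t)^{q+1}\le\exp(1)$. If $p(t,Z)\le2c$, then (12), (3) and $c_e\ge\varepsilon/m$ give
$$
p_e(t+1,Z)\le\exp(3)\,p_e(t,Z)+4\exp(1-2R)\le(2\exp(3)+1)\,c_e\le50c_e .
$$

**Proof of (A4).** Fix $s$, $C$ and $t$, and drop them from the notation. Let $\xi$ lie on the segment from $Z+v$ to $Z+v+\Delta$, so that $\xi\ge Z+v/2$. Put $B=\sum_{e\in C}w_e(\xi)v_e$. Concavity of $\phi$ gives
$$
z(\xi)\le z(Z)-B/2,\qquad w_e(\xi)\le w_e(Z).
$$
By (10) and $a_s(q+1)/t\le2$, the second derivative of $\exp(z)$ at $\xi$ in the direction $\Delta$ is at most
$$
\exp(z(\xi))\Big[\Big(\sum_{e\in C}w_e(\xi)\Delta_e\Big)^2+2\sum_{e\in C}w_e(\xi)\Delta_e^2\Big].
$$
Cauchy–Schwarz and $v\le1$ bound this by
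$$
\exp(z(Z))\,(B+2)e^{-B/2}\sum_{e\in C}w_e(Z)\frac{\Delta_e^2}{v_e}.
$$
We have $(B+2)e^{-B/2}\le2$. Summing over $s$ and $C$ and applying Taylor's formula proves (A4).

**Complexity.** Let $\xi^s_e=t\phi(a_sX_e/t)/\theta_s$. Then
$$
p_e(t,X)=-\frac1N\sum_{s=0}^Sw_{s,e}\exp\big(t(k-\sigma)/\theta_s\big)\,\partial_eW(\xi^s).
$$
One evaluation of the loads thus takes $S+1=O(\log m)$ applications of Lemma 4. The analysis of the outer loop in Appendix D uses only Lemma 3 and the cost of an evaluation, so it applies unchanged and completes the proof. ∎
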